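\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathcal T}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title{Nielsen equivalence in Fuchsian groups:\\ standard tuples and triangle groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Dutra and Weidmann classified the non-standard irreducible generating tuples of sufficiently large Fuchsian groups up to Nielsen equivalence. Two cases were left open: standard tuples, and triangle groups.

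We classify the standard generating tuples of every cocompact Fuchsian group. Their exponents are complete invariants outside two explicit families of groups, and in these families we determine all coincidences. This solves a problem of Lustig and Moriah and finishes the classification of irreducible generating tuples of sufficiently large Fuchsian groups. For triangle groups we prove that special markings are irreducible and unique if all three orders are at least $4$, and for arbitrary orders under a condition on the boundary degree. The statement fails for the $(2,5,5)$ group.

As an application we classify, up to isotopy, the vertical Heegaard splittings of closed orientable Seifert manifolds whose base is orientable and hyperbolic with at least two cone points.
\end{abstract}

\section{Introduction}

Let $\OO$ be a closed hyperbolic $2$-orbifold whose only singularities are cone points, and let $\Gamma$ be its fundamental group. Two generating $n$-tuples of $\Gamma$ are \emph{Nielsen equivalent} if the corresponding epimorphisms $F_n\to\Gamma$ differ by an automorphism of $F_n$. A tuple is \emph{reducible} if it is equivalent to a tuple with a trivial entry.

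The classification problem goes back to Zieschang \cite{Z}, who treated minimal generating tuples of surface groups. Peczynski, Rosenberger and Zieschang computed the rank of $\Gamma$ \cite{PRZ}, and Rosenberger brought the minimal generating tuples of most Fuchsian groups into a standard form \cite{R}. Lustig and Moriah used Fox calculus to tell such standard tuples apart \cite{L,LM1,LM2}.

Tuples of arbitrary size were classified by Louder for surface groups \cite{Lou}. Suppose that $\Gamma$ is \emph{sufficiently large}, that is, not a triangle group. Dutra showed that every irreducible generating tuple is then standard or comes from a special marking \cite{D1}. Dutra and Weidmann proved that special markings give irreducible tuples and that they are unique \cite{DW}. They single out two remaining problems: to classify the standard tuples, and to treat triangle groups. We solve the first and a large part of the second.

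\begin{definition}
Suppose that $\OO$ has $\ell\ge1$ cone points, and write
$$\Gamma=\langle a_1,\dots,a_h,s_1,\dots,s_\ell\mid s_1^{m_1},\dots,s_\ell^{m_\ell},\ Ws_1\cdots s_\ell\rangle,$$
where $W$ is the usual product of commutators or of squares. A \emph{standard tuple} consists of $a_1,\dots,a_h$ and the elements $s_i^{u_i}$, $i\ne j$, where $j$ is a fixed index and $\gcd(u_i,m_i)=1$. Put $u_j=1$. We call the $u_i$ the \emph{exponents} of the tuple and always read $u_i$ modulo $m_i$ and up to sign.
\end{definition}

\begin{theorem}\label{A}
Two standard tuples with exponent vectors $u\neq u'$ are Nielsen equivalent if and only if the surface underlying $\OO$ is a sphere, $\ell$ is even and, after renumbering, one of the following holds:
\begin{enumerate}
\item[(i)] $m_1=\dots=m_{\ell-1}=2$.
\item[(ii)] $m_1=\dots=m_{\ell-2}=2$, the orders $m_{\ell-1}$ and $m_\ell$ are odd, and
$$\{u,u'\}=\{(1,\dots,1,2,1),\ (1,\dots,1,1,2)\}.$$
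\end{enumerate}
Standard tuples with the same exponents are always Nielsen equivalent.
\end{theorem}

Together with \cite{D1,DW}, this classifies the irreducible generating tuples of all sufficiently large groups. For spheres, Lustig and Moriah proved that the exponents are invariants if at least five of the orders exceed $2$ (seven, if an odd number of them equal $2$), and under somewhat weaker technical conditions \cite{LM2}. They raise the determination of all exceptions as an open problem. The mechanism behind (i) is that of the rank drop in \cite{PRZ}. We do not know whether (ii) is among the possible exceptions that \cite{LM2} attributes to Rosenberger.

\begin{example}
In $\langle s_1,s_2,x,y\mid s_1^2,s_2^2,x^5,y^7,s_1s_2xy\rangle$ the triples $(s_1,s_2,x^2)$ and $(s_1,s_2,y^2)$ are equivalent. There are no other coincidences among the six exponent vectors.
\end{example}

We recall the second kind of tuple from \cite{DW}.

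\begin{definition}
Let $\OO'$ be a compact cone orbifold with one boundary circle. A map $\eta:\OO'\to\OO$ is an \emph{almost orbifold cover} if it is an orbifold cover except along $\partial\OO'$, which winds $d$ times around a small circle about a point of order $r$. A \emph{special marking} is such a map, with $d<r$ and $d\nmid r$, together with the Nielsen class of a minimal generating tuple $T'$ of $\pi_1^o(\OO')$ that has no exponent equal to $1$ (see Theorem~\ref{GL}).
\end{definition}

Standard tuples arise in the same way from maps of degree one, with arbitrary exponents.

\begin{theorem}\label{B}
Let $\Gamma$ be a hyperbolic triangle group and $(\eta,[T'])$ a special marking such that $\eta_*(T')$ generates $\Gamma$. Suppose that
\begin{equation}\tag{H}
\text{all three cone orders of $\OO$ are at least $4$,\quad or\quad $d\le r-5$.}
\end{equation}
Then $\eta_*(T')$ is irreducible and is not equivalent to a standard tuple. Every special marking that represents its Nielsen class is isomorphic to $(\eta,[T'])$.
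\end{theorem}

So both main theorems of \cite{DW} about special markings hold in triangle groups with orders at least $4$. Some hypothesis is needed.

\begin{theorem}\label{C}
The $(2,5,5)$ triangle group has two non-isomorphic special markings that represent the same Nielsen class of generating triples.
\end{theorem}

We do not classify the special markings that fail (H). Nor do we address whether every non-standard irreducible tuple of a triangle group comes from a special marking; for pairs see \cite{FR,D2}.

\smallskip
Standard tuples are the tuples of vertical Heegaard splittings. Let $M$ be a closed orientable Seifert manifold over an orientable $\OO$, with exceptional fibres of types $(m_i,\beta_i)$, $1\le i\le\ell$, where $\ell\ge2$. Every non-empty proper subset $I\subset\{1,\dots,\ell\}$ defines a vertical splitting, one of whose handlebodies contains the fibres indexed by $I$. Put $J=\{i:\beta_i\not\equiv\pm1 \bmod m_i\}$.

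\begin{theorem}\label{D}
The vertical Heegaard surfaces defined by $I$ and $I'$ are isotopic if and only if $I'\cap J$ equals $I\cap J$ or $J\setminus I$.
\end{theorem}

The multiplicities $m_i$ are unrestricted here, in contrast to what can be deduced from \cite{LM1,LM2}. Recall that every irreducible splitting of $M$ is vertical or horizontal \cite{MS}.

\section{Strategy of proof}

A version of the determinant invariant of Lustig and Moriah proves Theorem~\ref{A} unless $\OO$ is a sphere with at most two orders different from $2$. In the remaining cases that invariant has too few representations to work with, and we split $\Gamma$ along a curve instead. A tuple becomes a graph labelled in the two factors, which we simplify alternately on the two sides. As in \cite{W,DW}, we show by a diamond argument that the outcome does not depend on choices. Exactly one diamond fails to close, and it produces case (ii). This is Section~\ref{standard}.

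A triangle group does not split. In Section~\ref{triangle} we work instead in the hyperbolic cone surface defined by the marking. The aim is to show that a basis element of $F_n$ with elliptic image in $\Gamma$ can be made elliptic in $\pi_1^o(\OO')$. An element that does not wind fully around the boundary is hyperbolic by plane geometry. For elements that do wind around it, we analyse the last folds of a folding sequence. This is in the spirit of Whitehead's cut vertex lemma, as proved in \cite{HW} and used for boundary words in \cite{Min}. One local configuration survives, which we call a kite. Kites cause the failure in Theorem~\ref{C}, and we show that they are harmless when all orders are at least $4$.

Section~\ref{heegaard} deduces Theorem~\ref{D}.

\section{Standard generating tuples}\label{standard}

\subsection{Equivalences between standard tuples}

We use two known results.

\begin{theorem}[Grushko, Lustig; see \cite{L,W} and {\cite[\S\S3.1--3.2]{DW}}]\label{GL}
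A free product of $n$ non-trivial cyclic groups has rank $n$. Every generating $n$-tuple is Nielsen equivalent to a tuple of generators of the factors, and these generators are unique up to inversion. Entries that are conjugate into a factor need only be permuted, inverted, or conjugated by other entries in this process.
\end{theorem}

For the group of an orbifold with boundary, the generator of the $i$-th finite factor is a power $s_i^{u_i}$ of the loop around a cone point. Again we call the $u_i$ the exponents.

\begin{theorem}[\cite{PRZ}]\label{rank}
A sphere with $\ell\ge3$ cone points has a group of rank $\ell-1$, unless $\ell$ is even, one order is odd and all the others are $2$. In that case the rank is $\ell-2$.
\end{theorem}

If $u_j=u_{j'}=1$, the entry $s_{j'}$ can be turned into $s_j$ by multiplying it by powers of the other entries and inverting. So the class of a standard tuple depends only on its exponents. By Theorem~\ref{GL} it does not depend on the geometric generating set either.

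In case (i) put $w=s_1\cdots s_{\ell-1}=s_\ell^{-1}$. The elements $s_1s_i$, $2\le i<\ell$, generate all words of even length in $s_1,\dots,s_{\ell-1}$. Hence for odd $u$
$$(s_1,\dots,s_{\ell-1})\sim(s_1s_2,\dots,s_1s_{\ell-1},w^u).$$
Every exponent has an odd representative $u$ prime to $m_\ell$. Then $w$ is a power of $w^u$, so we may replace $s_1s_{\ell-1}$ by the word $s_1s_{\ell-2}\cdots s_1$ of odd length, and then by $s_1$. This gives the class of $(s_1,\dots,s_{\ell-2},w^u)$.

In case (ii) put $x=s_{\ell-1}$ and $y=s_\ell$, and drop the two relations that give them finite order. The words of even length in the resulting group form a free group of rank $\ell-1$. Both
$$(s_1s_2,\dots,s_1s_{\ell-2},s_1x,x^2)\quad\text{and}\quad(s_1s_2,\dots,s_1s_{\ell-2},s_1y,y^2)$$
are bases of it, so they are equivalent. In $\Gamma$ we have $x\in\langle x^2\rangle$ and $y\in\langle y^2\rangle$. The two tuples are therefore equivalent to $(s_1,\dots,s_{\ell-2},x^2)$ and $(s_1,\dots,s_{\ell-2},y^2)$.

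It remains to show that there are no other equivalences.

\subsection{Determinants and traces}\label{det}

Let a group act on $\mathbb C^N$ by matrices whose determinants have modulus $1$. Let $T$ be a generating $n$-tuple, and suppose that the space of $1$-cocycles has dimension $nN$. Evaluation on $T$ is then an isomorphism onto $\mathbb C^{nN}$. The modulus $D(T)$ of its determinant, in a fixed basis, is invariant under Nielsen moves.

\begin{lemma}\label{easy}
Equivalent standard tuples have equal exponents if $h\ge1$, if at least three orders exceed $2$, or if $\ell=3$.
\end{lemma}

\begin{proof}
In the first two cases choose an $m_i$-th root of unity $\lambda_i\ne\pm1$ for each $m_i>2$, and put $\lambda_i=-1$ otherwise. There is a representation $\Gamma\to\mathrm{SL}_2(\mathbb C)$ in which $s_i$ is diagonalizable with eigenvalues $\lambda_i^{\pm1}$. For $h\ge1$ this holds because a diagonal matrix is both a square and a commutator. For $h=0$ it holds because the product of two non-central matrices from given conjugacy classes can have any trace.

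No $s_i$ has eigenvalue $1$, so a cocycle may be prescribed freely on all generators but one $s_j$. Since $c(s^u)=(1+s+\dots+s^{u-1})c(s)$, a standard tuple has
$$D(T)=\mathrm{const}\cdot\prod_i|1-\lambda_i^{u_i}|^2.$$
For equivalent tuples, $|1-\lambda^{u_i}|/|1-\lambda^{u_i'}|$ is therefore independent of the $m_i$-th root of unity $\lambda\neq\pm1$. The product of these ratios over all such $\lambda$ is $1$. So each ratio is $1$, and $u_i=u_i'$.

The remaining case is $\Gamma=\langle x,y\mid x^p,y^q,(xy)^2\rangle$ with $p,q\ge3$, where we use the classical commutator trace (compare \cite{FR}). Standard pairs are equivalent to pairs $(x^u,y^v)$. Let $\alpha\in\frac\pi p\Z$ and $\beta\in\frac\pi q\Z$ lie in $(0,\pi/2]$. Represent $\Gamma$ in $\mathrm{PSL}_2(\mathbb C)$ with $\tr x=2\cos\alpha$, $\tr y=2\cos\beta$ and $\tr xy=0$. The quantity
$$\tr[x^u,y^v]-2=4(\cos^2\alpha+\cos^2\beta-1)\Bigl(\frac{\sin u\alpha\,\sin v\beta}{\sin\alpha\,\sin\beta}\Bigr)^2$$
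is a Nielsen invariant. Put $f(\alpha)=|\sin u\alpha/\sin u'\alpha|$ and $g(\beta)=|\sin v\beta/\sin v'\beta|$. Equivalence gives $f(\alpha)g(\beta)=1$ whenever $\alpha+\beta\ne\pi/2$.

If $p,q\ge4$, these pairs $(\alpha,\beta)$ form a connected bipartite graph. So $f$ and $g$ are constant, and they equal $1$ as before. If $p=3$ then $f=1$, so $g(\beta)=1$ for $\beta\neq\pi/6$. If $\pi/6$ occurs then $g(\pi/6)=1$, because $v,v'\equiv\pm1\bmod6$. The case $q=3$ is symmetric.
\end{proof}

\subsection{Labelled graphs}

For the rest of this section $\OO$ is a sphere with $\ell\ge4$, at most two orders differ from $2$, and (i) does not hold. Cone points of order less than $5$ admit only the exponent $1$. We may therefore write $\Gamma=A*_CB$ with
\begin{gather*}
A=\langle e_1,\dots,e_k,x\rangle\cong\Z_2^{*k}*\Z_p,\qquad B=\langle b,s\rangle\cong\Z_2*\Z_q,\\
C=\langle\delta\rangle,\qquad \delta=e_1\cdots e_kx=bs.
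\end{gather*}
Here $k\ge1$, $p\ge2$, $q\ge5$, and $k$ is even if $p=2$. By Theorem~\ref{rank}, $\Gamma$ has rank $n=k+2$. Call $\Gamma$ \emph{exceptional} if $k$, $p$ and $q$ are all odd.

\begin{lemma}\label{Bsub}
\begin{enumerate}
\item The subgroups of $B$ of finite index and rank at most $2$ are $B$, $B_1=\langle s,bsb\rangle$ and, for even $q$, $B_2=\langle\delta,s^2\rangle$.
\item If $V=\langle\delta^a,g\rangle$ has finite index in $B$, then $g\in Cs^uC$ for some $u$, and $V\cap C=\langle\delta^a\rangle$.
\item If $\langle\delta^a,g\delta^{a'}g^{-1}\rangle$ has finite index in $B$, then $|a|=|a'|=1$ and $g\in CbC$.
\end{enumerate}
\end{lemma}

\begin{proof}
Euler characteristic bounds the index in (1) by $3$. A subgroup of index $3$ contains an involution, so rank $2$ would give $\chi\ge-1/2$, whereas $\chi\le-9/10$. The subgroups of index $2$ are checked directly.

Let $L$ be the axis of $\delta$ in the Bass--Serre tree of $B$, whose vertices have valence $2$ and $q$. A folded graph for a subgroup of finite index cannot contain a $q$-vertex with trivial group and valence at most $4$.

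In (2), suppose that $L$ and $gL$ are disjoint. The folded graph of $V$ is then the circle $L/\langle\delta^a\rangle$ with an arc or a lollipop attached, and it has such a vertex. So $L$ and $gL$ share a $q$-vertex, which means $g\in Cs^uC$. The quotient $V/\ncl{\delta^a}$ is cyclic. If $\delta^a$ were a proper power in $V$, then by (1) this quotient would be a triangle group or a non-trivial free product.

In (3), the same argument shows that $L$ and $gL$ share an edge, so $g\in CbC$. The two circles are then glued along a segment of length $2$. Unless both circles have length $2$, the result is folded and has a forbidden vertex.
\end{proof}

\begin{definition}
A \emph{labelled graph} is a finite connected graph $R$ of rank $n$ whose edges are partitioned into sets $X$, $Z$ and $Y$. These edges carry labels in $A$, $C$ and $B$ respectively, and the labels must define an epimorphism $\pi_1R\to\Gamma$. The subgraphs $R_A$, $R_B$, $R_C$ have all the vertices of $R$, and edge sets $X\cup Z$, $Y\cup Z$, $Z$.
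\end{definition}

Since $\Gamma$ has rank $n$, a basis of loops in a connected subgraph is a minimal generating tuple of the subgroup it generates. We call this subgroup the \emph{group} of the subgraph. For the same reason the components of $R_A$, $R_B$ and $R_C$ have rank at most $k+1$, $2$ and $1$. We think of each component of $R_C$ as a single vertex, possibly carrying a loop, which we call a \emph{$C$-loop}.

We consider three moves.
\begin{enumerate}
\item[(M1)] Slide an edge of $X$ over another edge of $X\cup Z$, an edge of $Y$ over another edge of $Y\cup Z$, or an edge of $Z$ over another edge of $Z$.
\item[(M2)] Transfer an edge with label in $C$ between $Z$ and $X$, or between $Z$ and $Y$.
\item[(M3)] Add or remove an edge that has an endpoint of valence one.
\end{enumerate}

With these moves one can subdivide an edge according to a factorization of its label in $A$ or $B$, and insert or remove edges labelled $1$. So a petal of a subdivided rose can be replaced by any other word for the same element of $A*_CB$. It can also be slid around another petal, one edge at a time. Hence \emph{roses representing Nielsen equivalent tuples are connected by moves}.

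\begin{definition}
$R$ is \emph{$A$-saturated} if every path in $R_A$ with label in $C$ has the same endpoints and label as a path in $R_C$. An \emph{$A$-saturation} $R^A$ of $R$ is an $A$-saturated graph obtained by sliding the edges of $R_A$ over each other arbitrarily and redistributing them between $X$ and $Z$. We define $R^B$ in the same way.

We call $R$ \emph{terminal} if the group of some component of $R_A$ has finite index in $A$. We call it \emph{blocked} if it has no $B$-saturation.
\end{definition}

Suppose that $q$ is odd, and that vertices $v_1,v_2$ carry $C$-loops labelled $\delta$ and are joined by an edge of $Y$ labelled $b$. We have $b\delta b=s^2\delta^{-1}$. So slides turn these three edges into a $C$-loop $\delta$ at $v_1$, an edge of $Z$ labelled $1$ from $v_1$ to $v_2$, and a loop of $Y$ labelled $s^2$. We call this an \emph{untwisting}.

\begin{lemma}\label{sat}
\begin{enumerate}
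\item If $R$ is not terminal, then $R^A$ exists and is unique up to (M1). It is obtained by moves (M1) and transfers from $X$ to $Z$.
\item If $R$ is not blocked, then $R^B$ is unique up to (M1). It is obtained by moves (M1), transfers from $Y$ to $Z$, and untwistings.
\item If $R$ is blocked, some component of $R_B$ has group $B_1$ and no $C$-loop, or group $B_2$ and at most one $C$-loop. The graph stays blocked under the moves in (1) and when a leaf is added.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K$ be a component of $R_A$ with group $V$. The label $g$ of a path from the base vertex to a vertex $v$ determines a double coset $VgC$. This is a boundary component of the covering orbifold associated with $V$. Two vertices are joined by a path with label in $C$ exactly when they determine the same boundary component. A vertex lies on a closed path with non-trivial label in $C$ exactly when its boundary component is a circle.

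If $V$ has infinite index, its boundary circles generate distinct factors in a free decomposition of $V$ into cyclic groups. By Theorem~\ref{GL}, the $C$-loops of $K$ represent distinct boundary circles. Moves (M1) then make the other boundary circles loops as well. Sliding the edges of a maximal tree around loops, we join vertices with the same boundary component by edges labelled in $C$. This saturates $K$.

In any saturation, moves (M1) turn the loops outside $Z$ into generators of a fixed set of complementary factors. By Theorem~\ref{GL} these generators are determined by the Nielsen class of $K$. This proves (1), and it also handles the components of $R_B$ of infinite index.

Now let a component of $R_B$ have a group $V$ of finite index, and apply Lemma~\ref{Bsub}. When saturated, the component has one of two forms, up to (M1):
\begin{itemize}
\item one $C$-loop, and a loop labelled $s^u$ or $bs^ub$;
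\item two $C$-loops joined by an edge labelled $b$, in which case $V=B_2$.
\end{itemize}
The form is determined by the exponents and by the boundary circles that the vertices meet. For $V=B_1$ and $u=1$ the labels $s$ and $bsb$ are interchangeable, since $\delta^2=bsb\cdot s$. This gives uniqueness.

It also shows that a saturation fails to exist in exactly two cases. Either $V=B_1$ and neither exponent is $1$, or $V=B_2$, its exponent is not $1$, and both boundary circles are met. By the rank bound these conditions persist when the component grows, which gives (3).

Finally, the $C$-loops already present can be kept in the saturation unless there are two of them and $V=B$. By Lemma~\ref{Bsub}(3), an untwisting then applies.
\end{proof}

\subsection{The outcome of a labelled graph}

If $p=2$, let $A^+$ be the torsion-free subgroup of index $2$ in $A$. It is the group of a surface with one boundary circle, and it has rank $k$. The quotient
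$$\Gamma/\ncl{A^+}=\langle b,s\mid b^2,s^q,(bs)^2\rangle$$
is dihedral.

\begin{lemma}\label{term}
Let $K$ be a component of $R_A$ whose group $V$ has finite index.
\begin{enumerate}
\item $K$ is the only such component. It has rank $n-1$, unless $p=2$ and $V=A^+$.
\item If $\Gamma$ is exceptional and $p\ge5$, then $V=A$.
\item $R$ is not blocked.
\end{enumerate}
\end{lemma}

\begin{proof}
If $V$ has index $i\ge2$, its rank is at least $1+i(k/2-1/p)$. This exceeds $k$ unless $p=i=2$, and then the rank is $k$ only for $V=A^+$. Two such components would have total rank more than $n$, except for two copies of $A^+$ when $n=4$. But conjugates of $A^+$ do not generate $\Gamma$. This proves (1).

In (2), the same estimate gives $i\le3<p$. If $i\ge2$, then $V$ has two free factors conjugate to $\langle x\rangle$. So $\Gamma/\ncl x$ has rank at most $n-2$, contradicting Theorem~\ref{rank}.

For (3), let $K'$ be a blocked component of $R_B$. Suppose first that $p=2$. If $K'$ has group $B_1$, then $\Gamma/\ncl s$ has rank at most $n-2$. If it has group $B_2$, then $\Gamma/\ncl{s^2}$ has rank at most $n-1$. Both contradict Theorem~\ref{rank}.

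So $p\ge3$, and $R/K$ has rank one. Hence $K\cap K'$ contains a $C$-loop. By Lemma~\ref{sat}(3), $K'$ has group $B_2$ and only one $C$-loop. Counting ranks, $K\cap K'$ is connected and $K\cup K'$ has rank $n$. Then $\Gamma=\langle A,B_2\rangle$, which is false because $\Gamma/\ncl{A,s^2}\cong\Z_2$.
\end{proof}

We define the \emph{outcome} $o(R)$ of a terminal graph as follows. If $K$ has rank $n-1$, write $\pi_1R=\pi_1K*\langle t\rangle$, and let $g$ be the label of $t$.
\begin{itemize}
\item If $V=A$ and $p\ge3$, then $o(R)$ is the set $AgA\cup Ag^{-1}A$. We write $o(R)=u$ if this set contains $s^u$.
\item If $p=2$ and $V=A$, take the pair $(\delta,g)$. If $p=2$ and $V=A^+$, take the labels of a basis complementary to $\pi_1K$. Then $o(R)$ is the Nielsen class of this pair in the dihedral quotient. We write $o(R)=u$ for the class of $(\delta,s^u)$.
\item For any other $V$, put $o(R)=2$.
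\end{itemize}

Different exponents $u$ give different outcomes. For the double cosets, normal forms give $As^uA\cap B=Cs^uC$, and we apply Theorem~\ref{GL} to the pair $(\delta,s^u)$ in $B$. In the dihedral case, an automorphism of $F_2$ that preserves a map to $\{\pm1\}$ acts by $\pm1$ on the anti-invariant part of the first homology of its kernel. So it preserves $\pm u$.

In the exceptional case we modify the definition. If $p\ge5$, we also record the exponent of $x$ in the Nielsen class of $K$. Outcomes are then pairs, and we identify $(2,1)$ with $(1,2)$. If $p=3$, we identify the outcomes $1$ and $2$.

\begin{lemma}\label{over}
If $R$ is terminal, then $o(R^B)=o(R)$.
\end{lemma}

\begin{proof}
Moves (M1) and transfers from $Y$ to $Z$ can only enlarge the free factor $\pi_1K$. They preserve it if it has rank $n-1$. If $A^+$ grows to $A$, the new generator maps to $\delta$ in the dihedral group, so the outcome is again unchanged.

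Consider an untwisting. If $V=A^+$, then $K$ has no $C$-loop, because the boundary of a surface with one boundary circle is not part of a basis. So $K$ is unaffected, and the complementary pair changes by Nielsen moves. Otherwise $K$ has rank $n-1$, so it contains $v_1$ or $v_2$. After the untwisting we have $g=s^2$.

If $K$ contains only one of $v_1,v_2$, its Nielsen class does not change. Before the move we had $g=b\delta b=s^2\delta^{-1}$, so the outcome is the same.

Suppose that $K$ contains both. If $V\ne A$, the outcome was already $2$. If $V=A$, then before the move we had $g=b\in As^{-1}A$. The tuple of $K$ changes from $(\delta,h\delta h^{-1},T_0)$ to $(\delta,h,T_0)$, for some $h\in A$ and some tuple $T_0$. In particular $A/\ncl\delta$ has rank at most $k-1$. By Theorem~\ref{rank}, or directly if $k=1$, both $k$ and $p$ are odd. So $\Gamma$ is exceptional, and for $p=3$ we are done.

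For $p\ge5$, let $u$ and $u'$ be the exponents of the two tuples. Let $A$ act on $\mathbb C$ by $e_i\mapsto-1$ and $x\mapsto\lambda=-e^{i\pi/p}$. Then $\delta$ acts by $-\lambda$, and a cocycle $c$ satisfies
$$c(h\delta h^{-1})=h\cdot c(\delta)+(1+\lambda)c(h).$$
The determinants of Section~\ref{det} therefore give
$$|1-\lambda^u|=|1+\lambda|\,|1-\lambda^{u'}|.$$
The left side is at least $2\sin(\pi/p)$. The right side is at most $2\sin(\pi/2p)\cdot2\cos(\pi/2p)=2\sin(\pi/p)$. Equality forces $u'=1$ and $u=2$. The outcome thus changes from $(2,1)$ to $(1,2)$, and these have been identified.
\end{proof}

We extend $o$ to non-terminal graphs. If $R$ is blocked, let $o(R)$ be a new symbol $*$. Otherwise put $o(R)=o(R^A)$ if $R$ is not $A$-saturated, and $o(R)=o(R^B)$ if it is.

This recursion ends. Let $E(R)$ be the groupoid of endpoints and labels of paths in $R_C$. It grows strictly at each step, and such groupoids on a finite vertex set satisfy the ascending chain condition. A graph saturated on both sides is terminal, with $V=A$, by the normal form theorem for $A*_CB$.

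\begin{proposition}\label{inv}
The outcome is invariant under (M1), (M2) and (M3).
\end{proposition}

\begin{proof}
Invariance under (M1) follows from Lemma~\ref{sat}. That lemma also gives $o(R)=o(R^A)$ for every non-terminal $R$. Hence transfers between $X$ and $Z$ preserve the outcome: two graphs related in this way have the same $R_A$, so they are both terminal or have a common $A$-saturation.

We claim that $o(R)=o(R^B)$ whenever $R$ is not blocked, and argue by descending induction on $E(R)$. By Lemma~\ref{over} and the definition, we may assume that $R$ is neither terminal nor $A$-saturated. After moves (M1) we can write the three edge sets as
$$R=(X_1\cup X',Z,Y),\qquad R^A=(X',Z\cup X_1,Y),\qquad R^B=(X_1\cup X',Z_2,Y_2).$$
Put $R'=(X',Z_2\cup X_1,Y_2)$. It differs from $R^B$ by transfers from $X$ to $Z$, so $o(R')=o(R^B)$.

The graphs $R^A$ and $R'$ differ by slides within their $B$-subgraphs. If one is blocked then so is the other, and both have outcome $*$ by Lemma~\ref{term}(3). Otherwise they have a common $B$-saturation. Both have a larger groupoid than $R$, so $o(R^A)=o(R')$ by induction. This proves the claim.

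Two graphs related by a transfer between $Y$ and $Z$ are both blocked or have a common $B$-saturation. So the claim gives invariance under (M2).

For (M3), take a sequence of moves (M1) and (M2) that makes the smaller graph terminal or blocked, and perform it with the leaf present. The resulting two graphs have the same outcome.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
By Lemma~\ref{easy}, only the groups $A*_CB$ above remain. A standard tuple with exponents $(u_p,u_q)$ at $x$ and $s$ is equivalent to $(e_1,\dots,e_k,x^{u_p},s^{u_q})$. Its rose is terminal. The outcome is $u_q$, or $(u_p,u_q)$ if $\Gamma$ is exceptional and $p\ge5$. By Proposition~\ref{inv} this is a Nielsen invariant, up to the identification that corresponds to (ii). If $\Gamma$ is not exceptional and $p\ge5$, exchanging $p$ and $q$ shows that $u_p$ is an invariant too.
\end{proof}

\section{Triangle groups}\label{triangle}

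\subsection{Cone surfaces}

In this section $\OO$ is the double of a hyperbolic triangle. The lifts of its two halves are called \emph{chambers}.

\begin{lemma}\label{knapp}
Let $\Delta\subset\mathbb H^2$ be a triangle such that the rotations about its vertices through twice its angles lie in $\Gamma$.
\begin{enumerate}
\item No angle of $\Delta$ exceeds $2\pi/3$.
\item The angle at a vertex whose stabilizer has order $r$ is at most $4\pi/r$.
\item If all three orders of $\OO$ are at least $4$, then $\Delta$ is a chamber.
\end{enumerate}
\end{lemma}

\begin{proof}
By Knapp \cite{Kn}, see also \cite{KS}, the angles divided by $\pi$ are unit fractions or form one of the triples
$$\bigl(\tfrac1a,\tfrac1a,\tfrac2b\bigr),\ \bigl(\tfrac12,\tfrac1a,\tfrac2a\bigr),\ \bigl(\tfrac13,\tfrac1a,\tfrac3a\bigr),\ \bigl(\tfrac1a,\tfrac1a,\tfrac4a\bigr),\ \bigl(\tfrac2a,\tfrac2a,\tfrac2a\bigr),\ \bigl(\tfrac13,\tfrac17,\tfrac27\bigr).$$
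In the first listed case $b$ is odd and the rotations generate a $(2,a,b)$ group. In the other listed cases they generate a $(2,3,a)$ group with $a\ge7$, which is maximal.

Singerman's list of inclusions \cite{Si} shows that a triangle group properly containing another one has an order $2$ or $3$. It also shows that a vertex stabilizer of the subgroup has index at most $4$ in that of the larger group. For the third vertex in the first listed case, the index is at most $2$. The three statements follow.
\end{proof}

Consider an almost orbifold cover with $d<r$. Coning off its boundary gives a closed oriented hyperbolic cone surface $S$. It has an \emph{apex} $Q$ of angle $\theta=2\pi d/r$, and the \emph{cone points} of $\OO'$, of angles $2\pi/m_j$. Write $\Sigma=S\setminus\{Q\}$, $G=\pi_1^o(\Sigma)$, and $\varphi:G\to\Gamma$ for the holonomy. Let $n$ be the rank of $G$ and $w$ a counterclockwise loop around $Q$. The map $\varphi$ is injective on finite subgroups. In a special marking every $m_j$ is at least $5$.

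The universal cover of $\mathrm{PSL}_2(\mathbb R)$ acts on $\mathbb R$. Let $\zeta$ be its central element $t\mapsto t+1$, and let $\rot$ be the translation number. Developing the unit tangent field of an immersed closed curve gives a preferred lift of its holonomy. For instance $\rot\tilde w=\theta/2\pi$.

Let $\Sigma_0\subset\Sigma$ be a compact suborbifold with $\chi(\Sigma_0)<0$. Orient its boundary curves so that $\Sigma_0$ lies on their right, and let $c_i$ be their lifts. The Toledo invariant of $\varphi$ on $\Sigma_0$ is
\begin{equation}\label{toledo}
|\chi(\Sigma_0)|-\sum_i\rot c_i .
\end{equation}
It is at most $|\chi(\Sigma_0)|$. Equality holds exactly when $\varphi|_{\Sigma_0}$ is the holonomy of a complete hyperbolic structure on the interior. This is \cite[Theorems 1, 3 and 12]{BIW}, applied to a finite surface cover.

\begin{lemma}\label{nonsep}
$\varphi$ is injective on the group of the complement of a non-separating simple arc from $Q$ to $Q$.
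\end{lemma}

\begin{proof}
The lifts of the two boundary curves satisfy $cc'=\tilde w\zeta^{-1}$, which moves every point of $\mathbb R$ to the left. So $\rot c+\rot c'\le0$, and \eqref{toledo} is maximal. If the complement is an annulus, then $c$ is conjugate to $c'^{-1}$ and strictly smaller than it. So its holonomy cannot have finite order.
\end{proof}

Let $\widetilde S$ be the metric completion of the universal cover of $\Sigma$. It is a CAT$(-1)$ space, whose added points we also call apexes. It has a developing map to $\mathbb H^2$. Every element of $G$ of infinite order either has an axis in $\widetilde S$ or is conjugate to a power of $w$.

Assume (H). Put $\varepsilon=\pi/r$ if all orders are at least $4$, and $\varepsilon=\pi-\theta/2$ otherwise. In both cases $\theta\le2\pi-2\varepsilon$. Call a geodesic in $\widetilde S$ \emph{taut} if its angle at every apex it passes through is at most $2\pi-2\varepsilon$.

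\begin{lemma}\label{taut}
Let $Q_0,Q_1,\dots\in\mathbb H^2$ be the developed images of successive apexes on a taut geodesic. For $j\ge1$ we have $d(Q_0,Q_j)>d(Q_0,Q_{j-1})$, and the angle at $Q_j$ between $Q_{j-1}$ and $Q_0$ is less than $\varepsilon$. In particular, if $g$ has a taut axis, then $\varphi(g)$ has infinite order.
\end{lemma}

\begin{proof}
If $\varepsilon>\pi/2$, a taut geodesic passes through no apex. Otherwise let $L=d(Q_{j-1},Q_j)$. We have $\sin\varepsilon\cosh(L/2)\ge1$. Indeed, if this failed there would be an isosceles triangle with base $Q_{j-1}Q_j$ and base angles $\varepsilon$. That contradicts Lemma~\ref{knapp}(2) or (3), since the vertices of a chamber lie in different orbits.

The inequality says that the points closer to $Q_{j-1}$ than to $Q_j$ are seen from $Q_j$ within angle $\varepsilon$ of $Q_{j-1}$. The same holds with $Q_{j+1}$ in place of $Q_{j-1}$. The angle at $Q_j$ between $Q_{j-1}$ and $Q_{j+1}$ is at least $2\varepsilon$. So a point closer to $Q_{j-1}$ than to $Q_j$ is closer to $Q_j$ than to $Q_{j+1}$. Induction finishes the proof.
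\end{proof}

A geodesic with an angle greater than $\theta$ at an apex crosses its own translate under the stabilizer of that apex. Tightening a simple arc creates no crossings, because the cone points have angle at most $\pi$. So the geodesic representative of a simple arc has angles at most $\theta$, and is taut.

\begin{lemma}\label{inj}
Let $S$ satisfy (H), and let $S'$ be another such cone surface. Suppose that an isomorphism $G'\to G$ commutes with the holonomies and takes $w'$ to $w$. Then it is induced by an isomorphism of the almost orbifold covers.
\end{lemma}

\begin{proof}
The two surfaces have the same $\theta$. Their apexes correspond, and corresponding apexes have the same developed image. Call a simple arc from $Q$ to $Q$ \emph{straight} if its geodesic representative passes through no apex.

We claim that the same arcs are straight in $S$ and $S'$. Take a counterexample whose developed endpoints are as close as possible, and suppose that it is broken in $S'$. Its pieces are straight simple arcs, and they are shorter by Lemma~\ref{taut}. So they are straight in $S$ too.

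The angle between consecutive pieces is at most $\theta$ in $S'$. This can be read off from the order of the endpoints and their $w$-translates, so it holds in $S$ as well. The two angles agree modulo $2\pi$, and hence are equal. So the broken path is also a geodesic in $\widetilde S$, a contradiction.

The Delaunay decomposition of $\widetilde S$ with respect to its apexes consists of convex polygons with straight simple sides. The same arcs cut $\widetilde S'$ into polygons with the same side lengths and angles. This gives an equivariant isometry that commutes with the developing maps.
\end{proof}

\subsection{Spines and folds}

A \emph{spine tree} is the preimage in $\widetilde S$ of a spine of $\Sigma$ that contains the cone points as vertices and has no other leaves. It is a planar $G$-tree, and its boundary lines are the axes of the conjugates of $w$. A \emph{corner} is a pair of edges that are consecutive in the cyclic order at a vertex.

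Let $N$ be the translation length of $w$ in a spine tree. There are then $N$ orbits of corners. We say that $g$ \emph{encircles $Q$} in this tree if its axis contains $N$ consecutive edges of a boundary line. In that case the translates of the axis cross every edge and pass through all orbits of corners, with at most one exception.

Suppose that the axis of $g$ in $\widetilde S$ has an angle greater than $j\theta$ at the apex fixed by $w$. Then the ends of this axis and those of its $w^j$-translate are linked. So in every spine tree the axis contains $jN$ consecutive edges of a boundary line. With Lemma~\ref{taut} we obtain:

\begin{lemma}\label{enc}
Assume (H). If $g$ has infinite order and $\varphi(g)$ has finite order, then $g$ encircles $Q$ in every spine tree. \qed
\end{lemma}

A simple arc $\tau$ from $Q$ to a cone point $P$ of order $m$ gives a splitting
$$G=G_0*\langle s\rangle,\qquad w=w_0s.$$
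Here $G_0$ is the group of the complement of $\tau$, $w_0$ is its boundary, and $s$ is a clockwise loop around $P$.

\begin{lemma}\label{fold}
Let $G_1$ be a free product of $n$ cyclic groups and $\psi:G_1\to G$ an epimorphism that is injective on finite subgroups. Let $\TT_0$ be a minimal $G_1$-tree with trivial edge groups and finite vertex groups. Let $f$ be an equivariant map from $\TT_0$ to a spine tree $\TT$ that sends edges to edges and is injective on the axis of $x\in G_1$. If $\psi(x)$ encircles $Q$ in every spine tree, then one of the following holds:
\begin{enumerate}
\item[(a)] $\psi$ is an isomorphism and $\TT_0$ is a spine tree.
\item[(b)] For some arc $\tau$, the map $\psi$ factors through epimorphisms
$$G_1\to G_0*\langle z\rangle\to G_0*\langle s\rangle,$$
where $z$ has infinite order and maps to $s^\nu$. Every $\langle z\rangle$-syllable of the cyclically reduced image of $x$ is $z^{\pm1}$.
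\end{enumerate}
Suppose moreover that $\psi(x)$ passes through every orbit of corners of every spine tree, and that all cone points are leaves of $\TT/G$. Then either $f$ is an isomorphism, or (b) holds for the splitting defined by one of these leaves.
\end{lemma}

\begin{proof}
Subdivide so that $\TT/G$ is bipartite, and factor $f$ into folds \cite{BF}. After each fold, replace the vertex groups by their images in $G$ and pass to the minimal subtree. This gives $G_i$-trees $\TT_i$, starting from $\TT_0$ and ending with $\TT$; we rename the groups so that $G_i$ acts on $\TT_i$. The axis of $x$ embeds in each of them.

All the groups have rank $n$. So a fold of edges $e_1,e_2$ with terminal vertices $y_1,y_2$ is of one of two kinds:
\begin{enumerate}
\item[(I)] The vertices $y_1,y_2$ lie in different orbits, and one of them, say $y_2$, has trivial stabilizer. The group does not change.
\item[(III)] We have $y_2=ty_1$, with trivial stabilizer. The element $t$ becomes a generator of a non-trivial finite vertex group.
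\end{enumerate}

Let $i$ be least such that $G_i=G$ and $\TT_i$ is a spine tree. If $i=0$ we have (a). Otherwise consider the fold from $\TT_{i-1}$ to $\TT_i$.

Let $y$ be the image of $y_2$ and $c$ the image of $e_2$. In case (III) let $c'=tc$ be the image of $te_1$. These edges are absent if they were removed in passing to the minimal subtree. Let $E$ be the set of images of the remaining edges at $y_2$.

The edges of $E$ lie in distinct orbits, none of which is that of $c$. A translate of the axis that enters $y$ along $E$ leaves along $E\cup\{c,c'\}$. Divide $E$ into maximal intervals of the cyclic order at $y$.

Suppose that some interval is adjacent to neither $c$ nor $c'$. Pull it off $y$ along a new edge $\lambda$, equivariantly. The result is a spine tree. If the interval is a full period at $y$, then $\lambda$ is never crossed. Otherwise the two corners at $y$ that contain $\lambda$ lie in different orbits, and neither is passed. Both alternatives contradict the hypothesis.

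So every interval is adjacent to $c$ or $c'$. In case (I), suppose that there are intervals on both sides of $c$. Pull them off together with $c$. A translate of the axis that crosses $\lambda$ to the new vertex continues along $c$, so again two orbits of corners are missed. If there is only one interval, then $\TT_{i-1}$ is a spine tree in which $e_1,e_2$ form a corner. This contradicts the choice of $i$.

So the fold is of kind (III). Perform it at first without imposing the finite order of $t$. Let $U$ consist of $c$, the intervals adjacent to $c$, and the $t^{-1}$-translates of the other intervals. Then $U$ contains one edge from each orbit at $y$, and it maps to an interval in $\TT_i$. Every turn at $y$ lies in a translate of $U\cup tU$.

Pull $U$ off $y$. This makes $y$ a leaf and gives splittings $G_{i-1}=G_0*\langle t\rangle$ and $G=G_0*\langle s\rangle$ in which all $\langle t\rangle$-syllables of $x$ are $t^{\pm1}$. This is (b).

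For the last statement, apply the same analysis to the final fold. The case of one interval in (I) is now impossible, since the corner $e_1,e_2$ is not passed. So this fold is of kind (III), and $y$ is already a leaf.
\end{proof}

Suppose that $x$ generates an infinite cyclic free factor of $G_1$ and that $\psi(x)$ has infinite order. We can then choose $\TT_0/G_1$ to be a wedge in which $x$ is one of the circles, mapped to the axis of $\psi(x)$. The axis misses an orbit of edges, so (a) cannot occur. Note also that, in (b), $\nu$ is the exponent at $P$ of the image of any minimal generating tuple of $G_1$.

\subsection{Kites}

Fix a special marking satisfying (H), with cone surface $S$.

\begin{definition}
Suppose that $\OO$ has orders $p,q,r\ge4$ and that $d=r-1$. A \emph{kite} is an edge $\tau$ of a chamber of $S$ that joins $Q$ to a cone point $P$ of angle $2\pi/p$ and exponent $2$. Here $p$ is the order of the image of $P$, and $q$ is the remaining order.
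\end{definition}

\begin{lemma}\label{ping}
Let $\tau$ be a simple arc from $Q$ to a cone point $P$ of order $m$ and exponent $\nu$, where $2\le\nu\le m/2$. Let
$$g=u_1s^{\pm\nu}\cdots u_js^{\pm\nu},\qquad 1\ne u_i\in G_0,\quad j\ge1 .$$
If $\varphi(g)$ has finite order, then $\tau$ is homotopic to a kite.
\end{lemma}

\begin{proof}
Develop the geodesic representative of $\tau$, with endpoints $Q_0$ and $P_0$. If it is broken, Lemma~\ref{taut} shows that the angle between $Q_0$ and $P_0$ at its last apex exceeds $\varepsilon$. In any case $Q_0\ne P_0$.

We use a standard fact. Suppose that two counterclockwise rotations with distinct centres, through $2\alpha$ and $2\beta$, have as product a rotation through $2\gamma<2\pi$, computed in the universal cover. Then the three centres span a triangle with angles $\alpha$, $\beta$, $\pi-\gamma$.

The lifts of $w_0$ and $s$ satisfy $c_0\tilde s=\tilde w\zeta^{-1}$ and $\rot\tilde s=-1/m$. Suppose that $G_0$ is infinite. Then $\rot c_0\ge0$ by \eqref{toledo}. If $\rot c_0>0$, the equation $\tilde s^{-1}=(\zeta\tilde w^{-1})c_0$ yields a triangle with an angle $\pi-\pi/m$. This contradicts Lemma~\ref{knapp}(1).

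So $\varphi(G_0)$ is the group of a complete hyperbolic structure. The set where $c_0t<t$ is then the interval of discontinuity stabilized by $w_0$. If instead $G_0$ is finite, $c_0$ is a minimal clockwise rotation, of order at least $5$.

Parametrize the circle by angle as seen from $P_0$. Suppose that $c_0\tilde s^\nu t=t-1$ for some $t$. The arc $K=[t-\nu/m,t]$ is then the complement of a fundamental interval for $w_0$ in the set where $c_0$ moves points to the left. Non-trivial elements of $G_0$ map the complement of $K$ properly into $K$. The elements $s^{\pm\nu}$ map $K$ into the closure of its complement. So $\varphi(g)$ maps $K$ properly into itself and has infinite order.

Hence there is no such $t$. Since $\rot c_0>-1/2$, the element $\tilde y=\zeta c_0\tilde s^\nu$ moves some point to the right, and therefore all points. It is smaller than $\tilde w$, so it is a counterclockwise rotation. The equation $\tilde w=\tilde y\tilde s^{1-\nu}$ gives a triangle with angle $(r-d)\pi/r$ at $Q_0$ and angle $(\nu-1)\pi/m$ at $P_0$.

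By Lemma~\ref{knapp}(2) we have $r-d\le4$. So all orders are at least $4$, and the triangle is a chamber. As $m$ divides the order $p$ of $P_0$, we get $d=r-1$, $\nu=2$ and $m=p$.

Finally, $Q_0$ is a point of its orbit nearest to $P_0$. If $\tau$ were broken, rotating $Q_0$ through $2\pi/r$ about the last apex would bring it closer to $P_0$. So $\tau$ is an edge of a chamber.
\end{proof}

Let $\tau$ be a kite. Glue two chambers along their two sides at the vertex of order $q$. Cut $S$ along $\tau$ and insert the resulting bigon. In the new surface $S_\tau$ the point $Q$ is regular, $P$ is the apex and has angle $4\pi/p$, and there is a new cone point of order $q$.

Let $z$ be the clockwise loop around $P$ in $S_\tau$, which has holonomy $\varphi(s^2)$. Put $y=w_0z$. The group $G_0*\langle z\rangle=G_0*\langle y\rangle$ has the two quotients
$$G=G_0*\langle s\mid s^p\rangle\quad(z\mapsto s^2)\qquad\text{and}\qquad G_\tau=G_0*\langle y\mid y^q\rangle,$$
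and both are compatible with the holonomies. We mark $S_\tau$ with exponent $1$ at the new cone point and with the old exponents elsewhere. It then represents the same Nielsen class of $\Gamma$ as $S$.

Let $F_n\to\Gamma$ be given by $\eta_*(T')$. Suppose that it factors through an epimorphism onto a free product $G_1$ of $n$ cyclic groups, whose finite subgroups embed in $\Gamma$. A \emph{lift} of $G_1$ is an epimorphism from $G_1$ to $G$ or to some $G_\tau$ that commutes with the maps to $\Gamma$ and takes the basis of $F_n$ to the marked Nielsen class.

\begin{proposition}\label{main}
Suppose that $G_1$ has a lift. Let $x$ generate an infinite cyclic free factor of $G_1$ and have finite order in $\Gamma$. Then there is a lift $\psi$ such that $\psi(x)$ has finite order.
\end{proposition}

\begin{proof}
Assume that $\psi(x)$ has infinite order for every lift $\psi$.

\smallskip
\emph{From $S$ to $S_\tau$.} Let $\psi$ be a lift to $G$. By Lemmas~\ref{enc}, \ref{fold} and \ref{ping}, it factors through $G_0*\langle z\rangle$ for a kite $\tau$. The image $x'$ of $x$ in this group has syllables $z^{\pm1}$. Composing with the other quotient map gives a lift to $G_\tau$. If $S$ has no kite, we already have a contradiction.

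\smallskip
\emph{From $S_\tau$ to $S$.} Let $\psi$ be a lift to $G_\tau$. Either $\psi(x)$ is conjugate to a power of the boundary, or by Lemma~\ref{taut} its axis has an angle greater than $2\pi-2\pi/p$. As $p\ge5$, this is at least twice the angle of the apex. So in every spine tree the axis contains $2N$ consecutive edges of a boundary line, and it passes through every orbit of corners.

Apply the last statement of Lemma~\ref{fold} to a spine whose leaves include the one defining $G_0*\langle y\rangle$. Since the corner at the leaf in (b) is passed, its exponent is $1$. So that leaf is the new cone point. Thus $\psi$ factors through $G_0*\langle y\rangle$, and the image $x''$ of $x$ has syllables $y^{\pm1}$. Composing with the map to $G$ gives a lift to $G$.

The boundary segment on the axis passes the corner at the new cone point twice in succession. Otherwise the segment would have exactly $2N$ edges and would end at that cone point on both sides, with syllables of the opposite sign. As $q\ge4$, the ends of the axis and of its translate would then not be linked. Hence $x''$ or its inverse contains $yw_0^{-1}y=w_0z^2$.

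\smallskip
\emph{A decreasing complexity.} The kites are disjoint and end at different cone points. So there is a geometric generating set of $G$ that contains the loop $s$ for every kite, with $G_0$ generated by the other generators. Let $|\cdot|$ be cyclic length in this generating set, where each syllable from a finite factor counts once. On $G_0*\langle z\rangle$ let $\|\cdot\|$ be the analogous length, where each letter $z^{\pm1}$ counts once.

Choose a lift $\psi$ to $G$ that minimizes $|\psi(x)|$. Perform the two steps above, obtaining $x'$, $x''$ and a new lift $\psi'$ to $G$. Then $\|x'\|=|\psi(x)|$.

The elements $x'$ and $x''$ have the same image in $G_\tau$. So $x''$ arises from $x'$ by repeatedly replacing a syllable $y^j$ by $y^{j'}$, where $j'\in\{0,\pm1\}$, $j'\ne j$ and $j'\equiv j\bmod q$. Here $|j|\ge q-1\ge3$; say $j>0$.

Substituting $y=w_0z$ cancels no letter $z$. So the normal form contains $z(w_0z)^{j-1}$, of length at least $2|w_0|+3$. The replacement turns this subword into $w_0^{-1}y^{j'}$, of length at most $2|w_0|+1$. Thus $\|x''\|\le\|x'\|$.

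Since $x''$ contains $z^{\pm2}$, we have $|\psi'(x)|<\|x''\|\le|\psi(x)|$. This contradicts the choice of $\psi$.
\end{proof}

\subsection{Proof of Theorem~\ref{B}}

The marking provides a lift of $F_n$. If $\eta_*(T')$ were reducible, some basis element $x$ of $F_n$ would be trivial in $\Gamma$. By Proposition~\ref{main}, it has finite order under some lift, and so it is trivial there. This is impossible, because $G$ and $G_\tau$ have rank $n$.

Let $S'$ be the cone surface of a special marking or a standard tuple in the same Nielsen class. Its group $G'$ is obtained from $F_n$ by killing powers of some members of a basis. Applying Proposition~\ref{main} to these members one at a time gives a lift $\psi$ of $G'$.

Suppose that $S$ has a kite. Then $n\ge3$, for otherwise $S$ would be the double of a triangle, hence of a chamber, and $d=1$. So $S'$ is special, and it also satisfies (H). Exchanging $S$ and $S'$ shows that they have the same number of cone points. Hence $\psi$ is an isomorphism, by Theorem~\ref{GL}. Its target is $G$, because $S'$ has no exponent $1$.

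In all cases, then, we have a lift $\psi:G'\to G$. Choose an equivariant map $f$ from a spine tree $\TT_0$ of $\Sigma'$ to a spine tree of $\Sigma$ that sends edges to edges. Whenever the two edges of a corner of $\TT_0$ have the same image, fold them.

A fold of kind (I) at a corner gives a smaller spine tree of $\Sigma'$. A fold of kind (III) cannot occur. Its element $t$ would be carried by a circle in the spine. The spine has even first Betti number, so this circle misses a non-separating edge. By Lemma~\ref{nonsep}, $t$ would then have infinite order in $\Gamma$.

We may thus assume that $f$ is injective on the axis of the boundary element $w'$. Then $\psi(w')$ has infinite order, and its image in $\Gamma$ has finite order. By Lemma~\ref{enc} we can apply Lemma~\ref{fold} to $x=w'$. Alternative (b) would give a kite, by Lemma~\ref{ping}, and would make $\psi$ non-injective. We have excluded this combination. So $\psi$ is an isomorphism and $\TT_0$ is a spine tree for both surfaces.

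In this tree $w$ and $w'$ have the same length $N$, and $w'$ encircles $Q$. So $w'$ and $w^{\pm1}$ follow the same edges, and take the same turns except possibly for one turn at a cone point. In both surfaces, the corners at a cone point compose to the minimal positive rotation about it. If the sign is $+$, this determines the last turn, and $w'$ is conjugate to $w$.

Suppose that the sign is $-$. Then $\Sigma'$ is $\Sigma$ with its orientation reversed, except at one corner. Every cone point must carry this corner, so there is at most one cone point. If there is one, cut along the arc to it through that corner. We obtain a surface $\Sigma_0$ of positive genus with one boundary curve. The lift of this curve has translation number less than $1$ for both orientations: it is the lift of the loop around the apex, or it is smaller than $\tilde s^{-1}$. So \eqref{toledo} is positive for both orientations, which is absurd.

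By Lemma~\ref{inj}, $\psi$ is induced by an isomorphism of almost orbifold covers. It preserves the marked classes because it is a lift. In particular $S'$ is not standard. \qed

\subsection{Proof of Theorem~\ref{C}}

A map on a closed oriented surface defines a branched cover of the $(2,5,5)$ orbifold. Vertices and face centres lie over the two points of order $5$, and edge midpoints lie over the point of order $2$. Consider the map with vertex and edge permutations
$$(1\,2\,3)(4\,5\,6\,7\,8),\qquad(1\,4)(2\,5)(3\,7)(6\,8).$$
Its faces are $(1\,5\,3\,8\,7)$ and $(2\,6\,4)$, so it lies on a torus. Fix the corner of the triangular face at the trivalent vertex, and modify the map there in two ways.
\begin{itemize}
\item Insert an edge that ends at a new vertex of valence one. The vertices now have valences $4,1,5$, and both faces have length $5$.
\item Insert a loop that bounds a new face of length one. Both vertices now have valence $5$, and the faces have lengths $4,1,5$.
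\end{itemize}
Each of these gives an almost orbifold cover with $d=4$, $r=5$ and one cone point, of order $5$. Their apexes lie over different points of $\OO$, so the covers are not isomorphic.

Both covers contain the one-holed torus obtained by removing an arc that runs from the trivalent vertex, through the chosen corner, to the centre of the triangular face. Let $a,b\in\Gamma$ be the holonomies of a basis of its group. Let $x,y$ be the clockwise rotations through $2\pi/5$ about the developed ends of the arc. They generate $\Gamma$, and $(xy)^2=1$.

With a suitable base point, the boundary of the one-holed torus has holonomy $x^2y^2$. In the first cover the apex contributes $x$, so the loop around the cone point has holonomy $xy^2$. In the second cover the apex contributes $y$, so that loop has holonomy $x^2y$. With exponent $2$ we get two special markings, representing
$$(a,b,(xy^2)^2)\qquad\text{and}\qquad(a,b,(x^2y)^2).$$
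The first triple generates $\Gamma$, since the group it generates contains $x^2y^2$ and $xy^2$. Using $yxy=x^{-1}$ we find
$$(x^2y)^2(xy^2)^2=x^2yx^2(yxy)(yxy)y=x^2y^2\in\langle a,b\rangle .$$
So the two triples are Nielsen equivalent. \qed

\section{Vertical Heegaard splittings}\label{heegaard}

We recall the construction from \cite{LM1,Sch,MS}. Given $I$, choose an index $j\notin I$. Take the exceptional fibres indexed by $I$, horizontal loops around the other exceptional fibres except the $j$-th, and horizontal loops for $a_1,\dots,a_h$. Join them to a base point by horizontal arcs, and let $H_I$ be a regular neighbourhood of the resulting graph. Up to isotopy, $H_I$ depends only on $I$. Its complement is the handlebody defined by the complementary set of indices.

\begin{proof}[Proof of Theorem~\ref{D}]
A basis of $\pi_1H_I$ projects to a standard tuple of $\Gamma$. Its exponents are $\beta_i^{-1}$ for $i\in I$, and $1$ otherwise. So the set of indices with non-trivial exponent is $I\cap J$.

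Suppose that the two surfaces are isotopic. After replacing $I'$ by its complement if necessary, $H_I$ is isotopic to $H_{I'}$. The two tuples are then Nielsen equivalent. By Theorem~\ref{A}, either $I\cap J=I'\cap J$ or we are in case (i) or (ii). In case (i), and in case (ii) when one of the odd orders is $3$, the set $J$ has at most one element and there is nothing to prove. In the rest of case (ii), $J$ has two elements, and $I\cap J$ and $I'\cap J$ are complementary.

Conversely, let $i\notin I\cup J$, and suppose that $I\cup\{i\}$ is a proper subset. Choose $j\ne i$. Since $\beta_i\equiv\pm1\bmod m_i$, the section can be chosen so that the horizontal loop around the $i$-th fibre is a longitude of its solid torus. The loop is then isotopic to that fibre, so $H_I$ is isotopic to $H_{I\cup\{i\}}$.

If $J\ne\emptyset$, we may pass to complements so that $I\cap J=I'\cap J\ne\emptyset$. Both handlebodies are then isotopic to $H_{I\cap J}$. If $J=\emptyset$ and $\ell\ge3$, any two non-empty proper subsets are connected by adding and removing single indices. If $\ell=2$, the only two subsets are complementary.
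\end{proof}

\end{document}
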